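\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\HH}{{\mathbb H}}
\newcommand{\1}{{\bf 1}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Y}{{\mathcal Y}}
\newcommand{\pf}{\noindent{\bf Proof: }}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}
\begin{center}
{\Large\bf Modular invariance and rationality\\[2pt] of vertex operator algebras}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
It is proved that a self-dual vertex operator algebra $V$ of CFT type whose own trace function is modular invariant is $C_2$-cofinite, rational and holomorphic. Finite generation, unitarity and properties of the Zhu algebra are not assumed. The proof is effective: $V_n\subset C_2(V)$ for $n>11c/12$, where $c$ is the central charge. The method extends to finite families of modules and characterizes regularity in terms of modular invariance. As an application, explicit bounds are found for the $C_2$-algebra of every vertex operator algebra of moonshine type.
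\end{abstract}

\section{Introduction}

A basic task in the theory of vertex operator algebras is to understand how its finiteness conditions are related. Three of them are in constant use. A vertex operator algebra $V$ is \emph{rational} if its admissible modules are completely reducible. It is \emph{$C_2$-cofinite} if the vectors $a_{-2}b$ span a subspace $C_2(V)$ of finite codimension. The third condition is modular invariance of the trace functions, which says that the theory makes sense on a torus. Zhu's theorem \cite{Z}, \cite{DLM} connects them:
$$\text{rationality}\ +\ C_2\text{-cofiniteness}\ \Longrightarrow\ \text{modular invariance}.$$
For $V$ of CFT type the two conditions on the left together are equivalent to \emph{regularity}, the requirement that every weak module be a direct sum of irreducible ordinary modules \cite{L2}, \cite{ABD}.

Much work has gone into criteria for rationality. Dong and Jiang \cite{DJ} proposed to detect it by the semisimplicity of the Zhu algebra $A(V)$, and recalled the conjecture that rationality and regularity are equivalent. Their paper is our starting point, although none of its results is used below. McRae \cite{Mc} proved their criterion for simple self-dual $C_2$-cofinite algebras. He also showed that modular invariance makes the module category of such an algebra rigid. Recently Wang and Yang \cite{WY} proved that a simple $C_2$-cofinite algebra with modular invariant trace functions is rational.

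The theorems of \cite{Mc} and \cite{WY} take $C_2$-cofiniteness as a hypothesis, and there are few general ways to obtain it. It passes to fixed points of finite groups \cite{Mi}, \cite{R}. It holds for certain rational algebras generated in weight one or two \cite{SY}, and for unitary algebras with sufficiently many regular subalgebras \cite{DJX}. It is not among the axioms of conformal field theory, whereas modular invariance is. This leads to the question:
$$\text{Does modular invariance imply $C_2$-cofiniteness and rationality?}$$

We show that the answer is yes when the trace function of $V$ is modular invariant by itself. This is the situation of a meromorphic conformal field theory \cite{S}. Precisely, a self-dual vertex operator algebra of CFT type has this property if and only if it is regular and is its own only irreducible module (Theorem \ref{main}). We do not assume that $V$ is finitely generated or unitary, and we assume nothing about $A(V)$ or about other modules. If $c>0$ is the central charge, then $V$ turns out to be strongly generated in weights at most $c/2$, and $V/C_2(V)$ vanishes in weights above $11c/12$. For $C_2$-cofiniteness it is enough to test modular invariance on vectors of weight at most $2c$ (Theorem \ref{finite}).

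The method also applies to a finite family of modules whose trace functions span a modular invariant space. With no further hypothesis it gives a spanning theorem for $V$ (Theorem \ref{span}). If the modules and their contragredients are $C_1$-cofinite, then $V$ is strongly finitely generated (Theorem \ref{fg}). If they satisfy a boundedness condition, which $V$ itself always satisfies, then $V$ is $C_2$-cofinite. This characterizes regularity for self-dual algebras of CFT type (Theorem \ref{general}).

The main idea is to compare two orders of vanishing. A vector $v$ of weight $n$ orthogonal to $C_2(V)$ has no matrix coefficients between $V_m$ and $V_{m'}$ when $m+m'<n$. So a two-point function on the torus involving $v$ is very small when the torus degenerates. We place the second point at the torsion points. The resulting functions have weight $2n$, and their average order at the cusp is at least $n/4-c/24$. The valence formula allows at most $n/6$. Hence $n\leq c/2$. This argument treats primary vectors, and a second one shows that the Virasoro element is nilpotent modulo $C_2(V)$.

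The ingredients have a history. The dual of $V/C_2(V)$ was described through correlation functions in \cite{GN}, \cite{GG}. Specialization to torsion points is a standard tool for Jacobi forms \cite{EZ}, as is the Wronskian for vector-valued modular forms \cite{Ma}. The relation between modular forms and the nilpotency of the Virasoro element was investigated in \cite{G}, \cite{GK}.

Two limitations should be stated. We do not prove that rationality implies $C_2$-cofiniteness. For self-dual algebras of CFT type with one irreducible module we show that this conjecture is equivalent to modular invariance of the trace function. Also, for families with more than one module we do not know whether the boundedness condition can be removed.

\section{Trace functions}

Throughout, $V=(V,Y,\1,\omega)$ is a vertex operator algebra of central charge $c$ with $V=\bigoplus_{n\geq0}V_n$ and $V_0=\C\1$. We assume that $V$ is self-dual, that is, it has a non-degenerate invariant bilinear form $(\cdot,\cdot)$, normalized by $(\1,\1)=1$. The form is symmetric, $L(m)$ is adjoint to $L(-m)$, and $V$ is simple \cite{FHL}, \cite{L1}.

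The space $C_2(V)$ contains $L(-1)V$ and all $a_{-m}b$ with $m\geq2$. The quotient
$$R=V/C_2(V)=\bigoplus_{n\geq0}R_n$$
is a graded commutative algebra with product $\bar a\,\bar b=\overline{a_{-1}b}$ \cite{Z}. Homogeneous vectors strongly generate $V$ if and only if their classes generate $R$ \cite{L3}.

We write an irreducible ordinary module of lowest weight $h$ as $M=\bigoplus_{m\geq0}M(m)$, where $M(m)=M_{h+m}$, and put $\deg w=m$ for $w\in M(m)$. The contragredient module is $M'$. The module $M$ is \emph{$C_1$-cofinite} if the span $C_1(M)$ of the vectors $a_{-1}w$ with $\wt a>0$ has finite codimension.

The operators
$$Y[a,x]=Y(e^{xL(0)}a,e^x-1)=\sum_m a[m]x^{-m-1}$$
define a second vertex operator algebra structure on $V$, isomorphic to the first \cite{Z}, \cite{H1}. Its weight spaces $V_{[k]}$ are the eigenspaces of
\begin{equation}\label{L0}
L[0]=L(0)+\sum_{m\geq1}\frac{(-1)^{m-1}}{m(m+1)}L(m).
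\end{equation}
In particular a primary vector in $V_n$ lies in $V_{[n]}$.

Put $o(a)=a_{\wt a-1}$ for homogeneous $a$ and extend linearly. The trace function of $M$ is
$$Z_M(a,\tau)=\tr_M o(a)q^{L(0)-c/24},\qquad q=e^{2\pi i\tau}.$$
The group $\Gamma=SL_2(\Z)$ acts on functions on the upper half plane $\HH$ by $(f|_k\gamma)(\tau)=j(\gamma,\tau)^{-k}f(\gamma\tau)$, where $j(\gamma,\tau)$ is the usual automorphy factor. We write $Z_M|\gamma$ for the function whose value at $a\in V_{[k]}$ is $Z_M(a,\cdot)|_k\gamma$. The standard generators of $\Gamma$ are $S$ and $T$.

\begin{definition}
Irreducible ordinary modules $M^1,\dots,M^r$, with $r\geq1$, form a \emph{modular family} if all the series $Z_{M^i}(a,\tau)$ converge on $\HH$ and the span of $Z_{M^1},\dots,Z_{M^r}$ is stable under $\Gamma$. If $h_i$ is the lowest weight of $M^i$, we set
$$\tilde c=c-24\min_i\operatorname{Re}h_i.$$
\end{definition}

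We collect the known results needed in Section 5.

\begin{theorem}\label{known}
Suppose that $V$ is $C_2$-cofinite.

(1) {\rm\cite{Z}, \cite{ABD}, \cite{Mc}} There are finitely many irreducible modules. They are ordinary, and their trace functions are linearly independent. In each of them the vectors $a_{-2}w$ span a subspace of finite codimension. Every weak module is a sum of submodules of finite length. This part does not require self-duality.

(2) {\rm\cite{Z}, \cite{DLM}} If $V$ is rational, its irreducible modules form a modular family.

(3) {\rm\cite{Mc}} Suppose that $Z_V|S=\sum_Xs_XZ_X$, with $X$ running over the irreducible modules. Then the modules of finite length form a rigid finite tensor category. For each irreducible $W$ there are scalars $h_{W,X}$, given by open Hopf links, such that $Z_W|S=\sum_Xs_Xh_{W,X}Z_X$.

(4) {\rm\cite{WY}} Under the hypothesis of (3), $V$ is rational.
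\end{theorem}

Next we recall two-point functions. For $m\geq2$ let $p_m(x,\tau)$ be the elliptic function for the lattice $2\pi i(\Z\tau+\Z)$ which has poles only on the lattice and satisfies $p_m=x^{-m}+O(x)$. By uniqueness,
\begin{equation}\label{pm}
p_m(x/j(\gamma,\tau),\gamma\tau)=j(\gamma,\tau)^mp_m(x,\tau).
\end{equation}
Put $s=qe^x$ and $s'=e^{-x}$, so that $q=ss'$. For $|s|,|s'|<1$ the function $p_m$ differs from
$$\frac1{(m-1)!}\sum_{k\geq1}k^{m-1}\,\frac{s'^k+(-1)^ms^k}{1-q^k}$$
by an Eisenstein series in $q$, which is zero for odd $m$. Thus $p_m$ is holomorphic on the unit bidisc in $(s,s')$. For fixed real $\beta\notin\Z$, the value $p_m(2\pi i\beta,\tau)$ is bounded as $q\to0$.

For $u,v\in V_{[n]}$ define
\begin{equation}\label{F}
F_M(x,\tau)=Z_M(u[-1]v,\tau)+\sum_{m=2}^{2n}p_m(x,\tau)Z_M(u[m-1]v,\tau).
\end{equation}
Zhu's recursion formulas \cite[Section 4.3]{Z} say that
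\begin{equation}\label{rec}
F_M(x,\tau)=\tr_M Y_M(e^{xL(0)}u,e^x)Y_M(v,1)q^{L(0)-c/24}.
\end{equation}
This is an identity of formal series. Its proof uses only the Jacobi identity and the cyclicity of the trace, so it needs no finiteness condition on $V$.

\begin{lem}\label{twopoint}
Suppose that the trace functions in (\ref{F}) converge on $\HH$. Then, for $0<|s|,|s'|<1$,
$$F_M(x,\tau)=q^{h-c/24}\sum_{m,m'\geq0}A(m,m')\,s^ms'^{m'},$$
where the power series converges on the unit bidisc. The coefficient $A(m,m')$ is zero if the component of $Y_M(v,1)$ from $M(m)$ to $M(m')$ is zero.
\end{lem}

\pf By (\ref{F}), the function $q^{c/24-h}F_M$ is holomorphic on the bidisc. Consider the part of the trace (\ref{rec}) over $M(m)$ which passes through $M(m')$. It carries the factor
$$q^{h-c/24}q^me^{(m-m')x}=q^{h-c/24}s^ms'^{m'}.$$
Comparing coefficients gives the lemma. \qed

\section{Bilinear pairings}

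In this section we use the invariant form to turn statements about $C_2(V)$ into the vanishing of matrix coefficients.

Let $M$ be an irreducible ordinary module. Apply skew-symmetry to $Y_M$, take the adjoint \cite{FHL}, and identify $V'$ with $V$. The result is an intertwining operator $\Y$ of type $\binom{V}{M\ M'}$ which satisfies
\begin{equation}\label{adj}
(\Y(w,1)w',v)=\langle e^{L(1)}w',\,Y_M(v,-1)e^{L(1)}e^{\pi iL(0)}w\rangle
\end{equation}
for $w\in M$, $w'\in M'$ and $v\in V$. Denote by $[w,w']_n$ the component of $\Y(w,1)w'$ in $V_n$. From now on $w$ and $w'$ are homogeneous.

\begin{lem}\label{matrix}
Let $v\in V_n$ and $l\in\Z$. Suppose that $v$ is orthogonal to all $[w,w']_n$ with $\deg w+\deg w'<l$. Then the component of $Y_M(v,1)$ from $M(m)$ to $M(m')$ vanishes whenever $m+m'<l$.
\end{lem}

\pf The operator $e^{L(1)}e^{\pi iL(0)}\otimes e^{L(1)}$ restricts to an automorphism of the space $\bigoplus_{m+m'<l}M(m)\otimes M'(m')$. So (\ref{adj}) gives the assertion for $Y_M(v,-1)$. Its components agree with those of $Y_M(v,1)$ up to sign. \qed

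\begin{definition}
The module $M$ is \emph{bounded}, with bound $b\in\Z_{\geq0}$, if $[w,w']_n\in C_2(V)$ whenever $n>\deg w+\deg w'+b$.
\end{definition}

\begin{lem}\label{bounded}
The module $V$ is bounded with bound $0$. If $V$ is $C_2$-cofinite, then every irreducible ordinary module is bounded.
\end{lem}

\pf Since $V$ is simple, every intertwining operator of type $\binom{V}{V\ V}$ is a multiple of $Y$. So for $M=V$ the vector $[w,w']_n$ is a multiple of $w_kw'$ with $k=\wt w+\wt w'-n-1$. Here $k\leq-2$ if $n>\wt w+\wt w'$. For the second statement choose $b$ with $R_n=0$ for all $n>b$. \qed

\medskip
For a $C_1$-cofinite module a weaker form of boundedness holds. The proof uses the reduction of Nahm \cite{N} and Huang \cite{H2}, with coefficients in $R$.

\begin{lem}\label{c1}
Let $t\geq0$ be such that $M(m)\subset C_1(M)$ and $M'(m)\subset C_1(M')$ for $m>t$. Let $I$ be the ideal of $R$ generated by $R_1,\dots,R_{2t+2}$. Then there is $b\geq0$ such that the class of $[w,w']_n$ lies in $I$ whenever $n>\deg w+\deg w'+b$.
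\end{lem}

\pf Let $B_n(w,w')\in R_n$ be the class of $[w,w']_n$. For homogeneous $a\in V$ the iterate and commutator formulas give
\begin{align*}
B_n(a_{-1}w,w')&=\bar a\,B_{n-\wt a}(w,w')+\sum_{i\geq0}B_n(w,a_iw'),\\
B_n(w,a_{-1}w')&=\bar a\,B_{n-\wt a}(w,w')-\sum_{i\geq0}(-1)^iB_n(a_iw,w').
\end{align*}
If $\wt a>0$, each pair of arguments on the right has smaller total degree than the pair on the left. Choose homogeneous bases of $M$ and $M'$, and let $(w_\sigma,w'_\sigma)$ run over the finitely many pairs of basis vectors of degree at most $t$. By induction on the total degree,
\begin{equation}\label{reduce}
B_n(w,w')=\sum_\sigma\sum_{k=0}^{\deg w+\deg w'}y_{\sigma,k}\,B_{n-k}(w_\sigma,w'_\sigma),
\end{equation}
where the elements $y_{\sigma,k}\in R_k$ depend on $w,w'$ but not on $n$.

The $L(-1)$-derivative property gives
$$B_n(L(-1)w_\sigma,w'_\sigma)=(n-\wt w_\sigma-\wt w'_\sigma)B_n(w_\sigma,w'_\sigma).$$
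Apply (\ref{reduce}) to the left side, whose total degree is at most $2t+1$. Only the terms with $k=0$ survive modulo $I$. So the column ${\bf B}_n=(B_n(w_\sigma,w'_\sigma))_\sigma$ satisfies $n{\bf B}_n\equiv D{\bf B}_n$ modulo $I$, for a complex matrix $D$ independent of $n$. Choose $b\geq0$ so that no integer $n>b$ is an eigenvalue of $D$. Then the entries of ${\bf B}_n$ lie in $I$ for $n>b$, and the lemma follows from (\ref{reduce}). \qed

\section{Orders of vanishing}

A holomorphic function $f$ on $\HH$ is said to have \emph{order at least $\kappa$} if $f=O(|q|^\kappa)$ as $\operatorname{Im}\tau\to\infty$, uniformly in each vertical strip. By Cauchy's estimates the derivatives of $f$ then have the same property.

Let $\rho=e^{2\pi i/3}$. Suppose that $f\neq0$ has order at least $\kappa$ and that $f|_k\gamma\in\C f$ for all $\gamma\in\Gamma$. Every character of $\Gamma$ has order dividing $12$, so the valence formula applies to $f^{12}$. It gives
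\begin{equation}\label{valence}
\kappa+\tfrac13\ord_\rho f\leq\tfrac{k}{12}.
\end{equation}
We need a version for several functions.

\begin{lem}\label{wronski}
Let $\Gamma$ act transitively on the right on a finite set $\mathcal P$. For $P\in\mathcal P$ let $U_P$ be a space of holomorphic functions on $\HH$ of dimension at most $r$, whose elements have order at least $\kappa_P$. Assume that $U_P|_k\gamma\subset U_{P\gamma}$ for all $P$ and $\gamma$, and that some $U_P$ is nonzero. Then
$$\frac1{|\mathcal P|}\sum_{P\in\mathcal P}\kappa_P\leq\frac{k+r-1}{12}.$$
\end{lem}

\pf The inclusions are equalities, so all $U_P$ have the same dimension $l$, with $1\leq l\leq r$. Let $W_P\neq0$ be the Wronskian of a basis of $U_P$ with respect to $d/d\tau$. It has order at least $l\kappa_P$. The chain rule gives
$$W(f_1|_k\gamma,\dots,f_l|_k\gamma)=W(f_1,\dots,f_l)|_{l(k+l-1)}\gamma.$$
Hence $W_P|_{l(k+l-1)}\gamma$ is a multiple of $W_{P\gamma}$. Now apply (\ref{valence}) to $\prod_PW_P$ and divide by $l|\mathcal P|$. \qed

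\medskip
The next theorem is the foundation of the paper. It assumes nothing about the modules beyond modular invariance.

\begin{theorem}\label{span}
Let $M^1,\dots,M^r$ be a modular family. Let $b\geq0$ and $n\geq1$ be integers with
$$n>3b+\tilde c/2+r-1.$$
Then $V_n$ is spanned by $L(-1)V_{n-1}$, $L(-2)V_{n-2}$ and the vectors $[w,w']_n$, where $w\in M^i$, $w'\in(M^i)'$ and $\deg w+\deg w'<n-b$.
\end{theorem}

\pf Suppose that $0\neq v\in V_n$ is orthogonal to all these vectors. Then $L(1)v=L(2)v=0$, so $v$ is primary and $v\in V_{[n]}$. For $m>0$ the operator $L[m]$ is a combination of the $L(k)$ with $k\geq m$. So $v$ is primary for the second structure as well. That structure is self-dual, and therefore $v[2n-1]u=\1$ for some $u\in V_{[n]}$. By skew-symmetry,
$$u[2n-1]v=\1.$$
Form the functions $F_{M^i}(x,\tau)$ of (\ref{F}) with these $u$ and $v$.

Choose an odd prime $N$ with $N^2-1>2n$. Let $\mathcal P$ be the set of nonzero row vectors in $(\frac1N\Z/\Z)^2$, on which $\Gamma$ acts transitively. For $P=(\alpha,\beta)$ with $0\leq\alpha,\beta<1$, put
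$$f^i_P(\tau)=F_{M^i}(-2\pi i(\alpha\tau+\beta),\tau),\qquad U_P=\sum_{i=1}^r\C f^i_P.$$
We check the hypotheses of Lemma \ref{wronski}.

The vector $u[m-1]v$ lies in $V_{[2n-m]}$. So (\ref{pm}), (\ref{F}) and the periodicity in $x$ give $U_P|_{2n}\gamma\subset U_{P\gamma}$.

Fix $\tau$ with $Z_{M^1}(\1,\tau)\neq0$. Then $F_{M^1}(\cdot,\tau)$ is an elliptic function with a single pole, of order exactly $2n$. It has $2n$ zeros, so it cannot vanish at all $N^2-1$ points of order $N$. Hence some $U_P$ is nonzero.

It remains to estimate the orders. By Lemmas \ref{matrix} and \ref{twopoint}, the expansion of $F_{M^i}$ contains only monomials $s^ms'^{m'}$ with $m+m'\geq n-b$. At $x=-2\pi i(\alpha\tau+\beta)$ we have $|s|=|q|^{1-\alpha}$ and $|s'|=|q|^\alpha$. So for $\alpha\neq0$ the function $f^i_P$ has order at least
$$\kappa_P=(n-b)\min(\alpha,1-\alpha)-\tilde c/24.$$
The same is true for $\alpha=0$, directly from (\ref{F}). Since $N$ is odd,
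$$\sum_{(\alpha,\beta)\in\mathcal P}\min(\alpha,1-\alpha)=\sum_{a=1}^{N-1}\min(a,N-a)=\frac{N^2-1}4.$$

Lemma \ref{wronski} now yields
$$\frac{n-b}4-\frac{\tilde c}{24}\leq\frac{2n+r-1}{12}.$$
That is, $n\leq3b+\tilde c/2+r-1$, contrary to the hypothesis. \qed

\medskip
Theorem \ref{span} says nothing about the powers of $\bar\omega$. They are controlled by one-point functions.

\begin{theorem}\label{nil}
Let $M^1,\dots,M^r$ be a modular family of bounded modules with common bound $b$. Set
$$d=\Big\lfloor b+\frac{\tilde c}{12}+\frac{r-1}6\Big\rfloor,\qquad e=\min_i\ord_\rho Z_{M^i}(\1,\cdot).$$
If $K\geq0$ and $\bar\omega^K\neq0$ in $R$, then $K\leq d+e$.
\end{theorem}

\pf Let $\Omega$ be the orthogonal complement of $C_2(V)$ in $V$. We have $L(-m)V\subset C_2(V)$ for $m=1$ and for $m\geq3$, and $L(-2)$ preserves $C_2(V)$. Hence $L(m)\Omega=0$ for $m=1$ and for $m\geq3$, and $L(2)$ preserves $\Omega$.

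Since $L(-2)^K\1\notin C_2(V)$, there is $v_K\in\Omega\cap V_{2K}$ with $(v_K,L(-2)^K\1)=1$. Put $v_k=L(2)^{K-k}v_K$ for $0\leq k\leq K$. Then $v_k\in\Omega\cap V_{2k}$ and $v_0=\1$. By Lemma \ref{matrix}, $o(v_k)$ vanishes on $M^i(m)$ for $2m<2k-b$. So $Z_{M^i}(v_k,\cdot)$ has order at least
$$\kappa_k=k-b/2-\tilde c/24.$$

On $\Omega$, formula (\ref{L0}) reads $L[0]=L(0)-L(2)/6$. It follows that $\exp(-L(2)/12)v_k$ lies in $V_{[2k]}$. Put
$$g^i_k(\tau)=Z_{M^i}\big(\exp(-L(2)/12)v_k,\tau\big).$$
With a formal variable $z$ we have, modulo $z^{K+1}$,
$$\sum_kg^i_kz^k=\exp(-z/12)\sum_kZ_{M^i}(v_k,\cdot)z^k.$$

Let $E_4$ and $E_6$ be the Eisenstein series with constant term $1$, and let $\xi=E_6/E_4$. Then $\xi=1+O(q)$ is a meromorphic modular form of weight $2$ with a simple pole at $\rho$. Define $\phi^i_k$ for $k\leq K$ by
\begin{equation}\label{phi}
\sum_k\phi^i_kz^k=\exp\Big(\frac{\xi z}{12}\Big)\sum_kg^i_kz^k
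=\exp\Big(\frac{(\xi-1)z}{12}\Big)\sum_kZ_{M^i}(v_k,\cdot)z^k,
\end{equation}
again modulo $z^{K+1}$. By the first expression, the functions $E_4^k\phi^i_k$ for $1\leq i\leq r$ are holomorphic and span a space stable under $\Gamma$ in weight $6k$. By the second expression, they have order at least $\kappa_k$. If one of them is nonzero, Lemma \ref{wronski} with $|\mathcal P|=1$ gives
$$\kappa_k\leq(6k+r-1)/12,$$
which means $k\leq d$. So $\phi^i_k=0$ for $d<k\leq K$. Also $d\geq0$, because $\phi_0^i=Z_{M^i}(\1,\cdot)\neq0$.

Fix $i$ with $\ord_\rho\phi^i_0=e$ and omit it from the notation. Suppose that $K\geq d+e+1$. Inverting (\ref{phi}) gives
\begin{equation}\label{gk}
k!\,g_k=(-\xi/12)^k\,Q(k)\qquad(0\leq k\leq K),
\end{equation}
where
$$Q(X)=\sum_{l=0}^d\phi_l\,(-12/\xi)^l\,X(X-1)\cdots(X-l+1).$$
This is a polynomial of degree at most $d$ whose coefficients are meromorphic in $\tau$. Expand it at $\rho$ as
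$$Q(X)=(\tau-\rho)^{e'}Q_0(X)+\text{higher terms},\qquad 0\neq Q_0\in\C[X].$$
Since $Q(0)=\phi_0$, we have $e'\leq e$. One of the $d+1$ integers $k=e+1,\dots,e+d+1$ is not a root of $Q_0$. For this $k$, equation (\ref{gk}) gives $\ord_\rho g_k=e'-k<0$. But $g_k$ is holomorphic, a contradiction. \qed

\section{Rationality}

We first treat general families.

\begin{theorem}\label{general}
If $V$ has a modular family of bounded modules, then $V$ is $C_2$-cofinite. Moreover, $V$ is regular if and only if $V$ belongs to a modular family of bounded modules.
\end{theorem}

\pf Let $b$ be a common bound for the family. The vectors $[w,w']_n$ in Theorem \ref{span} then lie in $C_2(V)$. So $R_n=\bar\omega R_{n-2}$ for large $n$, and $R$ is a finitely generated $\C[\bar\omega]$-module. By Theorem \ref{nil} the element $\bar\omega$ is nilpotent. Hence $R$ is finite dimensional.

If $V$ belongs to the family, then $V$ is rational by Theorem \ref{known} (4), and hence regular. Conversely, a regular $V$ is rational and $C_2$-cofinite. Its irreducible modules form a modular family of bounded modules by Theorem \ref{known} (2) and Lemma \ref{bounded}. \qed

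\begin{theorem}\label{fg}
Suppose that $V$ has a modular family whose members and their contragredients are $C_1$-cofinite. Then $V$ is strongly finitely generated.
\end{theorem}

\pf Choose $t$, $I$ and $b$ so that Lemma \ref{c1} holds for every member of the family. Note that $\bar\omega\in I$. By Theorem \ref{span}, $R_n\subset I$ for all large $n$. For $n>2t+2$, an element of $I\cap R_n$ is a sum of products of elements of smaller weight. So $R$ is generated by finitely many of the finite dimensional spaces $R_n$. \qed

\medskip
Since $V$ is always bounded, no hypothesis on modules remains when the family consists of $V$ alone. This gives the main theorem.

\begin{theorem}\label{main}
Let $V$ be a self-dual vertex operator algebra of CFT type. The following are equivalent:

(a) The series $Z_V(a,\tau)$ converge on $\HH$, and there is a constant $\mu$ such that
\begin{equation}\label{S}
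Z_V(a,-1/\tau)=\mu\,\tau^kZ_V(a,\tau)
\end{equation}
for all $k\geq0$ and $a\in V_{[k]}$.

(b) $V$ is $C_2$-cofinite and rational, and $V$ is its only irreducible module.

When these conditions hold,
\begin{align}
R_n&=\bar\omega R_{n-2}&&\text{for }n>c/2,\label{b1}\\
\bar\omega^K&=0&&\text{for }K>5c/24,\label{b2}\\
R_n&=0&&\text{for }n>11c/12.\label{b3}
\end{align}
\end{theorem}

\pf Condition (b) implies (a) by Theorem \ref{known} (2). Assume (a). The generator $T$ multiplies $Z_V$ by $e^{-2\pi ic/24}$, so $V$ alone is a modular family. The function $Z_V(\1,\cdot)$ transforms by a character of $\Gamma$, so $c$ is rational and $\tilde c=c$. By (\ref{valence}),
$$0\leq e=\ord_\rho Z_V(\1,\cdot)\leq c/8.$$
By Lemma \ref{bounded} we may apply Section 4 with $r=1$ and $b=0$. Theorem \ref{span} gives (\ref{b1}). In Theorem \ref{nil} we have $d+e\leq c/12+c/8=5c/24$, which gives (\ref{b2}). Thus $R$ is spanned by the spaces $\bar\omega^KR_n$ with $K\leq5c/24$ and $n\leq c/2$. This proves (\ref{b3}), and $V$ is $C_2$-cofinite.

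Now Theorem \ref{known} (3) applies, with $s_X=0$ for $X\not\cong V$. For an irreducible module $W$, the function $Z_W|S$ is therefore a multiple of $Z_V|S$. So $Z_W$ is a multiple of $Z_V$, and $W\cong V$ by linear independence. In a finite tensor category over $\C$ the unit object has no non-split self-extension \cite{EO}. Hence every module of finite length is a direct sum of copies of $V$. By Theorem \ref{known} (1) the same holds for every weak module. \qed

\medskip
Invariance under a subgroup of finite index would not be enough. The even part of the $\beta\gamma$ system is the simple affine vertex operator algebra of $\mathfrak{sl}_2$ at level $-1/2$. Its trace functions are modular for a congruence subgroup, and it is not $C_2$-cofinite.

The theorem identifies what is missing in the holomorphic case of the conjecture recalled in \cite{DJ}.

\begin{coro}
Suppose that $V$ is rational and is its own only irreducible module. Then $V$ is regular if and only if condition (a) of Theorem \ref{main} holds.
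\end{coro}

Finitely many trace functions already decide $C_2$-cofiniteness.

\begin{theorem}\label{finite}
Suppose that $c$ is real and positive. Assume that $Z_V(a,\tau)$ converges on $\HH$ and satisfies (\ref{S}) for all $a\in V_{[k]}$ with $k\leq2c$. Then $V$ is $C_2$-cofinite.
\end{theorem}

\pf Since $Z_V(\1,i)>0$, we have $\mu=1$. The element $(ST)^3$ acts trivially on $\HH$, so $c\in8\Z$ and $c\geq8$. The proof of Theorem \ref{span} in weight $n$ uses trace functions only in weights at most $2n$. The proof of Theorem \ref{nil} with $K=d+e+1$ uses them only in weights at most $2K\leq5c/12+2\leq c$. So (\ref{b1}) holds for $c/2<n\leq c$, and $\bar\omega^K=0$ for some $K$ with $2K\leq c$.

Call a homogeneous vector $a$ a \emph{generator} if $0<\wt a\leq c/2$. Let $G_p$ be the span of the vectors $a^1_{-m_1}\cdots a^l_{-m_l}\1$, where the $a^i$ are generators, $m_i\geq1$ and $\sum\wt a^i\leq p$. As for the filtrations in \cite{L3}, we prove the following by induction on $t$:

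(i) if $x\in G_p$, $y\in G_{p'}$ and $p+p'=t$, then $x_jy\in G_t$ for all $j$, and $x_jy\in G_{t-1}$ for $j\geq0$;

(ii) $V_t\subset G_t$ if $t\leq c$.

Statement (i) is clear for $x=\1$. Let $x=a$ be a generator. The cases $j<0$ and $y=\1$ are clear. If $j\geq0$ and $y=a'_{-m}y'$, then $a_jy$ is a combination of $a'_{-m}a_jy'$ and the vectors $(a_ia')_{j-m-i}y'$ with $i\geq0$. Here $a_ia'\in G_{\wt a+\wt a'-1}$ by (ii), so all these vectors lie in $G_{t-1}$. Finally let $x=a_{-m}x'$. Then $x_jy$ is a combination of the vectors $a_{-m-i}x'_{j+i}y$ and $x'_{j-m-i}a_iy$ with $i\geq0$. The induction hypothesis and the case of a generator apply to these, and (i) follows.

Statement (ii) is clear for $t\leq c/2$. For $c/2<t\leq c$, the space $V_t$ is spanned by vectors $x_{-2}y$ and $\omega_{-1}y$ with $x,y$ of smaller weight. So (ii) follows from (i).

Therefore $U=\bigcup_pG_p$ is a vertex operator subalgebra. It contains $\omega$, is strongly generated in weights at most $c/2$, and agrees with $V$ in weights at most $c$. So $R_U=U/C_2(U)$ agrees with $R$ in weights at most $c$. A product of generators of total weight greater than $c/2$ has a factor whose weight lies in $(c/2,c]$, and hence it lies in $\bar\omega R_U$. Since $\bar\omega^K=0$ in $R_U$, the algebra $U$ is $C_2$-cofinite.

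Now $V$ is a $U$-module with finite dimensional weight spaces, and $U$ has finitely many irreducible modules. So $V$ has finite length over $U$. By Theorem \ref{known} (1), the vectors $a_{-2}v$ with $a\in U$ and $v\in V$ span a subspace of finite codimension in $V$. \qed

\section{An application: algebras of moonshine type}

In this section $V\neq\C\1$ satisfies the equivalent conditions of Theorem \ref{main}. As in the proof of Theorem \ref{finite}, $\mu=1$ and $c$ is a positive multiple of $8$. By (\ref{b1}), $V$ is strongly generated by $V_1,\dots,V_{c/2}$.

Results proved for holomorphic $C_2$-cofinite algebras now hold under the sole assumption of modular invariance. For example, if $c=8$ or $c=16$, then $V$ is a lattice vertex operator algebra \cite{DM}. If $c=24$, then $V_1$ is one of the Lie algebras on the list of Schellekens \cite{S}, \cite{EMS}.

Let $K(V)$ be the largest $K$ such that $L(-2)^K\1\notin C_2(V)$. This number is central to Gaberdiel's study of extremal theories \cite{G}, \cite{GK}. Recall that $V$ is \emph{extremal} of central charge $24k$ if it agrees with its Virasoro subalgebra in weights at most $k$.

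\begin{lem}\label{extremal}
If $V$ is extremal of central charge $24k$, then $k+1\leq K(V)\leq5k$.
\end{lem}

\pf The upper bound is (\ref{b2}). Since $c>1$, the Virasoro subalgebra $U$ is both universal and simple. So $U/C_2(U)=\C[\bar\omega]$ is a polynomial ring, and $V=U\oplus U^\perp$ as $U$-modules. The weights of $U^\perp$ are at least $k+1$.

If one of $x,y$ lies in $U$ and the other in $U^\perp$, then $x_{-2}y\in U^\perp$, using skew-symmetry. If both lie in $U^\perp$, then $x_{-2}y$ has weight at least $2k+3$. So in weight $2k+2$ the space $C_2(V)$ is contained in $C_2(U)\oplus U^\perp$, which does not contain $L(-2)^{k+1}\1$. \qed

\medskip
For $k=1$ the bound of Theorem \ref{nil} is attained. The next theorem applies to the moonshine module $V^\natural$ \cite{FLM}, for which the cubic relation appears in \cite{G}. The proof uses neither the Monster nor the construction of $V^\natural$.

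\begin{theorem}
Let $V$ be a self-dual vertex operator algebra of CFT type with $c=24$ and $V_1=0$, whose trace function is modular invariant. Then $V$ is regular and holomorphic, and it is strongly generated in weights at most $12$. Moreover,
$$L(-2)^2\1\notin C_2(V),\qquad L(-2)^3\1\in C_2(V),$$
and $V_n\subset C_2(V)$ for all $n>16$.
\end{theorem}

\pf The first assertions follow from Theorem \ref{main}. The function $Z_V(\1,\tau)=q^{-1}+O(q)$ is invariant under $\Gamma$, so it is the elliptic modular invariant minus $744$. Its value at $\rho$ is $-744$. In Theorem \ref{nil} we therefore have $e=0$ and $d=2$, and so $K(V)\leq2$. Lemma \ref{extremal} gives $K(V)=2$. By (\ref{b1}), $R$ is spanned by the spaces $\bar\omega^KR_n$ with $K\leq2$ and $n\leq12$. \qed

\end{document}
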